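\documentclass{amsart}
\usepackage{amssymb}
\title{S-spaces and the pseudo-intersection number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{definition}{{\bf Definition}}
\newtheorem{theorem}{{\bf Theorem}}
\newtheorem{corollary}[theorem]{{\bf Corollary}}
\newtheorem{lemma}[theorem]{{\bf Lemma}}
\newtheorem{proposition}[theorem]{{\bf Proposition}}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\torus}{{\mathbb T}}
\newcommand{\poset}{{\mathbb P}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\addm}{\operatorname{add}(\mathcal{M})}

\subjclass[2020]{03E02, 03E17, 03E35, 54A35, 54D65}
\keywords{S-space, weak HFD, pseudo-intersection number, P-ideal dichotomy, Souslin tree, tightness tree, Dowker space}

\begin{document}
\begin{abstract}
We prove that $\p=\omega_1$ implies that there is a strong S-space. Consequently, under the P-ideal dichotomy there are no S-spaces if, and only if, $\p>\omega_1$. It also follows that there is a strong S-space whenever $2^{\aleph_0}<2^{\aleph_1}$, and in every generic extension by a Souslin tree. In particular, there are S-spaces in all models of {\sf PFA}(S)[S]. The space is a weak HFD, built from a tower, Moore's oscillation function, and a category argument on a tree of finite choices.
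\end{abstract}
\maketitle

A regular Hausdorff space is an \emph{S-space} if it is hereditarily separable and not Lindel\"of, and an \emph{L-space} if it is hereditarily Lindel\"of and not separable. An S-space or L-space is \emph{strong} if all its finite powers are spaces of the same kind. The cardinal $\p$ is the least size of a family of subsets of $\omega$ whose finite subfamilies have infinite intersection, but which has no infinite pseudo-intersection.

Hajnal and Juh\'asz \cite{HJ} obtained S-spaces from {\sf CH} by constructing HFD's. Todorcevic \cite{T83} proved that {\sf PFA} implies that there are no S-spaces, and later that the P-ideal dichotomy, {\sf PID}, together with $\p>\omega_1$ suffices for this \cite{T11}. Is the hypothesis $\p>\omega_1$ necessary? This is the instance for S-spaces of a problem from \cite{T11}, formulated as General Problem 2 by Raghavan and Todorcevic \cite{RT}. The natural place to look for a negative answer is a model of {\sf PFA}(S)[S], the extension by a coherent Souslin tree S of a model of {\sf PFA} for S-preserving posets. There {\sf PID} holds and $\p=\omega_1$, while most other cardinal characteristics are $\omega_2$. Whether such models contain S-spaces has been an open question; see \cite{Yorioka} for a partial result towards their nonexistence.

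The known constructions from cardinal characteristics need more than $\p=\omega_1$. Todorcevic \cite{T89} obtained a strong S-space from $\mathfrak{b}=\omega_1$. The closest earlier result is the recent theorem of Carvalho and Rodrigues \cite{CR}, also based on Moore's oscillation theory, that $\addm=\omega_1$ yields a weak HFD, and thus an S-space. The consistency of an S-space with ${\sf PID}+\mathfrak{b}>\omega_1$ has been announced in \cite{Fields}. Recall that $\p\le\addm\le\mathfrak{b}$, and that $\addm=\omega_2$ in models of {\sf PFA}(S)[S]. We prove:

\begin{theorem}\label{main}
If $\p=\omega_1$, then there is a strong S-space.
\end{theorem}

By the theorem of Todorcevic on {\sf PID}, the hypothesis is the exact one in the presence of that dichotomy.

The proof uses two devices. The first is to unfold a family of choices into a tree of sets that all accumulate at one point, and then to argue by category on the branches of the tree; this resembles Definition 1 and Theorem 5 of Scheepers' study \cite{Scheepers} of countable tightness. There a Cohen generic branch defeats a strategy. Here generic branches are impossible, and so part of the tree must accumulate at a single point. The second device is to close off $\omega$ many times and use the finiteness of the support of a basic open set, as in Theorem 13 of \cite{Scheepers}, which goes back to Berner and Juh\'asz \cite{BJ}. The paper can be read without \cite{Scheepers}.

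In Section 1 we construct the tree in {\sf ZFC}. In Section 2 we carry out the category argument and bring in the hypothesis $\p=\omega_1$. Section 3 contains the main new step, a recursively defined coloring. In Section 4 we deduce Theorem \ref{main} and its consequences. The last two sections contain remarks and examples.

\section{A tree of requirements}

An ordinal is the set of its predecessors, so for a set $E$ of ordinals $E\setminus\gamma=\{\xi\in E:\xi\ge\gamma\}$. For a finite $a\subseteq\omega_1$ we let $a(0)<a(1)<\cdots$ enumerate $a$, and $a<b$ means that each element of $a$ is less than each element of $b$. When $c$ is a function on $[\omega_1]^2$, the notation $c(\alpha,\beta)$ presumes that $\alpha<\beta$. For $0<k<\omega$, a \emph{$k$-family} is an uncountable family of pairwise disjoint $k$-element subsets of $\omega_1$.

We use the main result of Section 4 of \cite{Moore} (Lemma 4.1 in the arXiv version):

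\begin{theorem}[Moore]\label{moore}
There is a function $\osc:[\omega_1]^2\to\omega$ such that for each $k$-family $\A$, each $l$-family $\B$ and each $q<\omega$ there are $a\in\A$ and $b_0,\dots,b_q\in\B$ with $a<b_m$ and
\[
  \osc(a(i),b_m(j))=\osc(a(i),b_0(j))+m
\]
for all $m\le q$, $i<k$ and $j<l$.
\end{theorem}

The next lemma is a routine variant of Moore's application of Kronecker's theorem in \cite{Moore}; see also \cite{PW18}.

\begin{lemma}\label{joint}
There are functions $e_n:[\omega_1]^2\to\omega\times\omega$, $n<\omega$, with the following property. Let $\A$ be a $k$-family and $\B$ an $l$-family, let $D\subseteq k\times\omega$ be finite, and let $j:D\to l$ and $x:D\to\omega\times\omega$ be functions. Then there are $a\in\A$ and $b\in\B$ such that
\begin{equation}\label{match}
  a<b \quad\mbox{and}\quad e_n\big(a(i),b(j(i,n))\big)=x(i,n)\mbox{ for all }(i,n)\in D.
\end{equation}
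\end{lemma}
\begin{proof}
Let $\torus={\mathbb R}/{\mathbb Z}$. Fix real numbers $\theta_{\alpha,n}$, for $\alpha<\omega_1$ and $n<\omega$, which together with $1$ are linearly independent over the rationals. Fix a map $\varphi:\torus\to\omega\times\omega$ such that the preimage of each point has nonempty interior. Put
\[
  e_n(\alpha,\beta)=\varphi\big(\osc(\alpha,\beta)\,\theta_{\alpha,n}+{\mathbb Z}\big).
\]

Let $\A$, $\B$, $D$, $j$ and $x$ be given. Let $O\subseteq\torus^D$ be the product of the interiors of the sets $\varphi^{-1}(x(i,n))$, $(i,n)\in D$. For $a\in\A$ let $\theta_a\in\torus^D$ have coordinates $\theta_{a(i),n}+{\mathbb Z}$. By Kronecker's theorem $\{m\theta_a:m<\omega\}$ is dense in $\torus^D$, so the open sets $O-m\theta_a$ cover $\torus^D$. By compactness there is a $q_a<\omega$ such that those with $m\le q_a$ cover. Passing to an uncountable subfamily of $\A$, we may assume that $q_a=q$ for all $a\in\A$.

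Take $a$ and $b_0,\dots,b_q$ as in Theorem \ref{moore}. Let $t_m\in\torus^D$ have coordinates $\osc(a(i),b_m(j(i,n)))\,\theta_{a(i),n}+{\mathbb Z}$. Then $t_m=t_0+m\theta_a$, and so $t_m\in O$ for some $m\le q$. Now $a$ and $b_m$ satisfy (\ref{match}).
\end{proof}

The functions $e_n$ are fixed from now on.

\begin{definition}\label{requirement}
Let $\A$ be a $k$-family and let $\gamma$ be a countable limit ordinal. A \emph{requirement at $\gamma$} is a pair $r=(\lambda_r,f_r)$, where $\lambda_r<\gamma$ and $f_r$ is a function from a finite subset of $k\times\omega$ into $(\omega_1\setminus\gamma)\times(\omega\times\omega)$. The \emph{columns} of $r$ are the first coordinates of the values of $f_r$. A requirement $s$ \emph{extends} $r$ if $\lambda_s\ge\lambda_r$ and $f_s\supseteq f_r$. Put
\[
  R_\gamma(r)=\{a\in\A:\ a\subseteq[\lambda_r,\gamma),\mbox{ and }e_n(a(i),p)=x\mbox{ whenever }f_r(i,n)=(p,x)\}.
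\]
We say that $\gamma$ is \emph{rich} for $\A$ if $R_\gamma(r)\neq\emptyset$ for each requirement $r$ at $\gamma$.
\end{definition}

If $s$ extends $r$, then $R_\gamma(s)\subseteq R_\gamma(r)$. Richness says that at each node of the tree of finite chains of requirements, the corresponding set of $k$-tuples accumulates at $(\gamma,\dots,\gamma)$ in the order topology. This is our counterpart of a tightness tree.

\begin{lemma}\label{rich}
For each $k$-family $\A$, uncountably many ordinals are rich for $\A$.
\end{lemma}
\begin{proof}
Let $\mathcal{N}$ be a countable elementary submodel of $H(\omega_2)$ which has $\A$ and $(e_n:n<\omega)$ as elements. It suffices to show that $\gamma=\mathcal{N}\cap\omega_1$ is rich. Suppose that $r$ is a requirement at $\gamma$ with $R_\gamma(r)=\emptyset$. Choose a nonempty finite $b^*\subseteq\omega_1\setminus\gamma$ containing the columns of $r$. Put $l=|b^*|$ and $D=\dom(f_r)$, and define $j:D\to l$ and $x:D\to\omega\times\omega$ by
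\[
  f_r(i,n)=\big(b^*(j(i,n)),\,x(i,n)\big).
\]
Let $W$ be the set of $\varepsilon<\omega_1$ for which there is a $b\in[\omega_1\setminus\varepsilon]^l$ such that (\ref{match}) fails for each $a\in\A$ with $a\subseteq[\lambda_r,\varepsilon)$. The parameters of this definition belong to $\mathcal{N}$, so $W\in\mathcal{N}$. The set $b^*$ witnesses that $\gamma\in W$. Thus $W$ is uncountable.

Recursively choose for $\nu<\omega_1$ an $a_\nu\in\A$, an $\varepsilon_\nu\in W$ and a witness $b_\nu$ for $\varepsilon_\nu$, so that $a_\nu\subseteq[\lambda_r,\varepsilon_\nu)$ and $b_\mu<a_\nu$ for all $\mu<\nu$. By Lemma \ref{joint} there are $\mu$ and $\nu$ such that $a_\mu$ and $b_\nu$ satisfy (\ref{match}). Since $a_\mu<b_\nu$ we have $\mu\le\nu$, and so $a_\mu\subseteq[\lambda_r,\varepsilon_\nu)$. This contradicts the choice of $b_\nu$.
\end{proof}

\section{Generic branches and towers}

We shall map the sets $R_\gamma(r)$ into a countable compact space, by a function over which we have no control. The following lemma shows that beyond some node all the images have a common point in their closures.

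\begin{lemma}\label{category}
Let $K$ be a countable compact space and let $\poset$ be a nonempty partially ordered set. For $r\in\poset$ let $Z_r$ be a nonempty subset of $K$, and assume that $Z_s\subseteq Z_r$ whenever $s$ extends $r$. Then there are $z\in K$ and $r^*\in\poset$ such that $z\in\overline{Z_r}$ for each $r$ extending $r^*$.
\end{lemma}
\begin{proof}
Otherwise, for each $z\in K$ the set $D_z=\{r\in\poset:z\notin\overline{Z_r}\}$ is dense in $\poset$. As $K$ is countable, there is a sequence $(r_t:t<\omega)$ meeting each $D_z$ such that $r_{t+1}$ extends $r_t$ for all $t$. Then $(\overline{Z_{r_t}}:t<\omega)$ is a decreasing sequence of nonempty closed sets with empty intersection, contradicting compactness.
\end{proof}

For the rest of this section and throughout Section 3, assume that $\p=\omega_1$. By a theorem of Rothberger \cite{Rothberger} (see also Section 6 of \cite{Blass}) there is then a \emph{tower} of length $\omega_1$. This is a sequence $(T_\xi:\xi<\omega_1)$ of infinite subsets of $\omega$ such that
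\begin{itemize}
\item[(T1)] $T_\xi\setminus T_\eta$ is finite whenever $\eta\le\xi$, and
\item[(T2)] for each infinite $A\subseteq\omega$ there is a $\xi$ such that $A\setminus T_\xi$ is infinite.
\end{itemize}
Fix such a tower. We give $\omega+1$ its order topology.

\begin{lemma}\label{escape}
Let $z\in(\omega+1)^k$ and let $M<\omega$ exceed all finite coordinates of $z$. If $Z\subseteq\omega^k$ and $z\in\overline{Z}$, then for all sufficiently large $\xi<\omega_1$ there is a $y\in Z$ such that $y(i)\notin T_\xi\setminus M$ for each $i<k$.
\end{lemma}
\begin{proof}
Put $I=\{i<k:z(i)=\omega\}$. Choose a sequence $(y_t:t<\omega)$ in $Z$ converging to $z$, with $y_t(i)=z(i)<M$ for all $t$ and all $i\notin I$. If $i\in I$ and $J\subseteq\omega$ is infinite, then $\{y_t(i):t\in J\}$ is infinite. Thus, applying (T2) once for each $i\in I$, we find an infinite $J\subseteq\omega$ and ordinals $\xi_i$ such that $y_t(i)\notin T_{\xi_i}$ for all $t\in J$ and $i\in I$.

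Suppose that $\xi\ge\xi_i$ for all $i\in I$. For $i\in I$ the set $T_\xi\setminus T_{\xi_i}$ is finite and $y_t(i)$ tends to infinity. Hence $y=y_t$ is as required for all sufficiently large $t\in J$.
\end{proof}

The point of the next proposition is that $M$ and $\xi$ do not depend on $r$.

\begin{proposition}\label{block}
Let $\A$ be a $k$-family, let $\gamma$ be rich for $\A$, and let $g:\gamma\to\omega$ be any function. Then there are an $M<\omega$, a countable ordinal $\xi>\gamma$ and a requirement $r^*$ at $\gamma$ with all columns below $\xi$, such that the following holds. For each requirement $r$ at $\gamma$ which extends $r^*$ and has all columns below $\xi$, there is an $a\in R_\gamma(r)$ with
\[
  g(a(i))\notin T_\xi\setminus M\quad\mbox{for each }i<k.
\]
\end{proposition}
\begin{proof}
For each requirement $r$ at $\gamma$ put
\[
  Z_r=\{(g(a(i)):i<k):\ a\in R_\gamma(r)\}.
\]
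These are nonempty subsets of $\omega^k$, as $\gamma$ is rich. Apply Lemma \ref{category} in $K=(\omega+1)^k$ to obtain $z$ and $r^*$, and let $M$ exceed all finite coordinates of $z$. For each $r$ extending $r^*$ fix a $\zeta(r)<\omega_1$ such that the conclusion of Lemma \ref{escape} holds for $Z_r$ and all $\xi\ge\zeta(r)$.

Only countably many requirements at $\gamma$ have all their columns below a given countable ordinal. Thus we can choose countable ordinals $\xi_0<\xi_1<\cdots$ so that $\xi_0$ exceeds $\gamma$ and the columns of $r^*$, and so that $\zeta(r)<\xi_{t+1}$ whenever $r$ extends $r^*$ and has all columns below $\xi_t$. Since a requirement has finitely many columns, $\xi=\sup_t\xi_t$ is as required.
\end{proof}

\section{Finally dense colorings}

\begin{definition}\label{fd}
Let $\theta$ be $2$ or $\omega$. A function $c:[\omega_1]^2\to\theta$ is \emph{$k$-finally dense} if for each $k$-family $\A$ there is a $\delta<\omega_1$ with the following property. For each finite $F\subseteq\omega_1\setminus\delta$ and each $h:k\times F\to\theta$ there is an $a\in\A$ such that $a\subseteq\delta$ and
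\[
  c(a(i),\beta)=h(i,\beta)\quad\mbox{for all }i<k\mbox{ and }\beta\in F.
\]
\end{definition}

For $\theta=2$ and $k=1$ this is the combinatorial content of a weak HFD, and the versions for larger $k$ serve to handle finite powers; see \cite{Juhasz}. We shall construct one function which is $k$-finally dense for all $k$. We need the following result from Section 3.1 of \cite{Walks}.

\begin{theorem}[Todorcevic]\label{rho}
There is a function $\rho:[\omega_1]^2\to\omega$ such that $\{\xi<\beta:\rho(\xi,\beta)\le n\}$ is finite for all $\beta<\omega_1$ and $n<\omega$, and such that for $\xi<\eta<\beta$,
\[
  \rho(\xi,\beta)\le\max\{\rho(\xi,\eta),\rho(\eta,\beta)\}\quad\mbox{and}\quad
  \rho(\xi,\eta)\le\max\{\rho(\xi,\beta),\rho(\eta,\beta)\}.
\]
\end{theorem}

Put $E_n(\beta)=\{\beta\}\cup\{\xi<\beta:\rho(\xi,\beta)\le n\}$. Theorem \ref{rho} says:
\begin{itemize}
\item[(E1)] The sets $E_n(\beta)$ are finite, increase with $n$, and have union $\beta+1$.
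\item[(E2)] If $\eta\in E_n(\beta)$, then $E_n(\eta)=E_n(\beta)\cap(\eta+1)$.
\end{itemize}
Next put
\[
  Y_n(\beta)=\Big(\bigcap_{\xi\in E_n(\beta)}T_\xi\Big)\setminus n.
\]
By (T1) each $Y_n(\beta)$ is infinite. From (E1) and (E2) we get:
\begin{itemize}
\item[(Y)] If $n\le m$ and $\eta\in E_m(\beta)$, then $Y_m(\beta)\subseteq Y_n(\eta)$.
\end{itemize}

\begin{definition}\label{recursion}
By recursion on $\beta<\omega_1$ we define, for all $\alpha<\beta$, a pair
\[
  d(\alpha,\beta)=(u(\alpha,\beta),w(\alpha,\beta))\in\omega\times\omega.
\]
Call $n<\omega$ an \emph{alarm} for $(\alpha,\beta)$ if there is an $\eta\in E_n(\beta)$ such that
\[
  \alpha<\eta<\beta\quad\mbox{and}\quad u(\alpha,\eta)\notin Y_n(\beta).
\]
If there is no alarm for $(\alpha,\beta)$, put $d(\alpha,\beta)=(0,0)$. Otherwise let $n$ be the least alarm, let $p$ be the least element of $E_n(\beta)$ which is greater than $\alpha$, and put $d(\alpha,\beta)=e_n(\alpha,p)$.
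\end{definition}

A requirement can prescribe $e_n(\alpha,p)$ for only finitely many $n$, and for only one $p$ per $n$. To control $d(\alpha,\beta)$ for several $\beta$ at once we must therefore confine the least alarms to a finite interval on which the sets $E_n(\beta)$ cohere. Proposition \ref{block} supplies the upper end of this interval. The lower end is obtained by prescribing a value of $u$ that raises no early alarm.

\begin{theorem}\label{constant}
Assume $\p=\omega_1$. For each $k$-family $\A$ there is a $\delta<\omega_1$ with the following property. For each finite $F\subseteq\omega_1\setminus\delta$ and all $w_0,\dots,w_{k-1}\in\omega$ there is an $a\in\A$ such that $a\subseteq\delta$ and $w(a(i),\beta)=w_i$ for all $i<k$ and $\beta\in F$.
\end{theorem}
\begin{proof}
For each $\gamma$ which is rich for $\A$, apply Proposition \ref{block} to the function $g(\alpha)=u(\alpha,\gamma)$, obtaining $M_\gamma$, $\xi_\gamma$ and $r_\gamma$. By Lemma \ref{rich} there is an $m^*<\omega$ such that $\dom(f_{r_\gamma})\subseteq k\times m^*$ for uncountably many rich $\gamma$. Among these choose $\gamma_0<\gamma_1<\cdots$ with $\xi_{\gamma_t}<\gamma_{t+1}$ for all $t<\omega$, and put $\delta=\sup_t\gamma_t$.

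Let $F$ and $w_0,\dots,w_{k-1}$ be given. We may assume that $F$ is nonempty. Put $\beta^*=\max F$ and write $E_n$ for $E_n(\beta^*)$. Choose $m_0\ge m^*$ with $F\subseteq E_{m_0}$. The intervals $[\gamma_t,\xi_{\gamma_t})$ are pairwise disjoint, so the finite set $E_{m_0}$ misses one of them. Denote that interval by $[\gamma,\xi)$, where $\xi=\xi_\gamma$. Note that $\gamma<\xi<\delta\le\beta^*$.

By (E1) there is a largest $m$ such that $E_m\cap[\gamma,\xi)=\emptyset$, and $m\ge m_0$. Put $H=E_m\setminus\gamma$. Then
\[
  F\subseteq H\subseteq[\xi,\beta^*].
\]
Choose $N>m$ so that $N\ge M_\gamma$ and $\gamma,\xi\in E_N$. For $m<n\le N$ put $p_n=\min(E_n\setminus\gamma)$. By the maximality of $m$ we have $\gamma\le p_n<\xi$. Finally choose a $v\in Y_m(\beta^*)$.

Define a requirement $r$ at $\gamma$ as follows. Let $\lambda_r<\gamma$ exceed $\lambda_{r_\gamma}$ and all elements of $E_N\cap\gamma$. Let $f_r$ be the extension of $f_{r_\gamma}$ by the values
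\[
  f_r(i,n)=(p_n,(v,w_i))\qquad(i<k,\ m<n\le N).
\]
This is a function, because $\dom(f_{r_\gamma})\subseteq k\times m^*$ and $m^*\le m$. Thus $r$ extends $r_\gamma$, and all its columns are below $\xi$. By Proposition \ref{block} there is an $a\in R_\gamma(r)$ such that $u(a(i),\gamma)\notin T_\xi\setminus M_\gamma$ for each $i<k$. In particular $a\subseteq\delta$.

Fix $i<k$ and put $\alpha=a(i)$. We have:
\begin{itemize}
\item[(a)] $\alpha<\gamma$, and each element of $E_N$ greater than $\alpha$ is at least $\gamma$.
\item[(b)] $e_n(\alpha,p_n)=(v,w_i)$ whenever $m<n\le N$.
\item[(c)] $u(\alpha,\gamma)\notin T_\xi\setminus M_\gamma$.
\item[(d)] $E_n(\beta)=E_n\cap(\beta+1)$ whenever $\beta\in H$ and $n\ge m$.
\end{itemize}
Here (a), (b) and (c) hold by the choice of $a$, and (d) holds by (E2).

\smallskip
\noindent{\bf Claim 1:} For each $\beta\in H$, $N$ is an alarm for $(\alpha,\beta)$.

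We have $\alpha<\gamma<\xi\le\beta$. By (d) both $\gamma$ and $\xi$ are in $E_N(\beta)$. Since $\xi\in E_N(\beta)$ and $N\ge M_\gamma$, we have $Y_N(\beta)\subseteq T_\xi\setminus M_\gamma$. Thus by (c), $\eta=\gamma$ witnesses that $N$ is an alarm.

\smallskip
\noindent{\bf Claim 2:} For each $\beta\in H$, $d(\alpha,\beta)=(v,w_i)$.

We use induction on $\beta\in H$. Consider $n\le m$ and $\eta\in E_n(\beta)$ with $\alpha<\eta<\beta$. Then $\eta\in E_m(\beta)\subseteq E_m$, and so $\eta\in H$ by (a). By the induction hypothesis and (Y),
\[
  u(\alpha,\eta)=v\in Y_m(\beta^*)\subseteq Y_n(\beta).
\]
Hence no $n\le m$ is an alarm for $(\alpha,\beta)$. By Claim 1 there is a least alarm $n$, and it satisfies $m<n\le N$. By (a), the least element of $E_n$ greater than $\alpha$ is $p_n$. Since $p_n<\xi\le\beta$, it follows from (d) that $p_n$ is also the least element of $E_n(\beta)$ greater than $\alpha$. Therefore $d(\alpha,\beta)=e_n(\alpha,p_n)$, which is $(v,w_i)$ by (b). This proves Claim 2.

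\smallskip
Since $F\subseteq H$ and $i<k$ was arbitrary, $a$ is as required.
\end{proof}

The passage from constant patterns to arbitrary ones is by a standard device, used for example in Proposition 3.6 of \cite{CR}.

\begin{theorem}\label{coloring}
If $\p=\omega_1$, then there is a function $c:[\omega_1]^2\to\omega$ which is $k$-finally dense for each $k$.
\end{theorem}
\begin{proof}
By the Hewitt--Marczewski--Pondiczery theorem, the product of $\omega_1$ copies of the discrete space $\omega$ has a countable dense subset $\{s_n:n<\omega\}$. Put
\[
  c(\alpha,\beta)=s_{w(\alpha,\beta)}(\beta).
\]
Given a $k$-family $\A$, take $\delta$ from Theorem \ref{constant}. Given a finite $F\subseteq\omega_1\setminus\delta$ and $h:k\times F\to\omega$, choose for each $i<k$ a $w_i$ such that $s_{w_i}(\beta)=h(i,\beta)$ for all $\beta\in F$. The set $a$ provided by Theorem \ref{constant} is as required.
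\end{proof}

\section{Hereditarily separable spaces and the P-ideal dichotomy}

For $c:[\omega_1]^2\to2$ and $\alpha<\omega_1$ define $x_\alpha\in{}^{\omega_1}2$ by
\[
  x_\alpha(\beta)=\begin{cases}0&\mbox{if }\beta<\alpha,\\ 1&\mbox{if }\beta=\alpha,\\ c(\alpha,\beta)&\mbox{if }\beta>\alpha.\end{cases}
\]
Let $X_c=\{x_\alpha:\alpha<\omega_1\}$, a subspace of the product space ${}^{\omega_1}2$. The following argument is the usual one for HFD-type spaces (see \cite{Juhasz}).

\begin{lemma}\label{space}
$X_c$ is not Lindel\"of. If $c$ is $k$-finally dense for all $k$ with $0<k\le n$, then $X_c^n$ is hereditarily separable.
\end{lemma}
\begin{proof}
The open sets $\{x\in X_c:x(\beta)=1\}$, $\beta<\omega_1$, are countable and cover the uncountable space $X_c$. Thus $X_c$ is not Lindel\"of.

Suppose that $X_c^n$ has a nonseparable subspace. Then there are points
\[
  y_\nu=(x_{\alpha(\nu,0)},\dots,x_{\alpha(\nu,n-1)}),\qquad\nu<\omega_1,
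\]
none of which is in the closure of its predecessors. Choose finite sets $G_\nu\subseteq\omega_1$ such that for no $\mu<\nu$ do we have
\begin{equation}\label{agree}
  x_{\alpha(\mu,l)}\restriction G_\nu=x_{\alpha(\nu,l)}\restriction G_\nu\quad\mbox{for all }l<n.
\end{equation}
Passing to an uncountable subsequence we may assume the following.
\begin{itemize}
\item The sets $\{\alpha(\nu,l):l<n\}$ form a $\Delta$-system with root $A$, and the sets $a_\nu=\{\alpha(\nu,l):l<n\}\setminus A$ all have the same size $k$.
\item For each $l<n$, either $\alpha(\nu,l)$ does not depend on $\nu$, or there is an $i_l<k$ such that $\alpha(\nu,l)=a_\nu(i_l)$ for all $\nu$.
\item The sets $G_\nu$ form a $\Delta$-system with root $G$, and for each $l<n$ the function $x_{\alpha(\nu,l)}\restriction G$ does not depend on $\nu$.
\end{itemize}
As the points $y_\nu$ are distinct, $0<k\le n$. Take $\delta$ as in Definition \ref{fd} for the $k$-family $\{a_\nu:\nu<\omega_1\}$. Only countably many $\mu$ satisfy $a_\mu\subseteq\delta$. Choose $\nu$ above all of these so that $F=G_\nu\setminus G$ is disjoint from $\delta$. For $i<k$ and $\beta\in F$ put $h(i,\beta)=x_{a_\nu(i)}(\beta)$. There is a $\mu$ such that $a_\mu\subseteq\delta$ and
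\[
  x_{a_\mu(i)}(\beta)=c(a_\mu(i),\beta)=x_{a_\nu(i)}(\beta)\quad\mbox{for all }i<k\mbox{ and }\beta\in F.
\]
Then $\mu<\nu$ and (\ref{agree}) holds, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Reduce the function of Theorem \ref{coloring} modulo $2$. The resulting $c:[\omega_1]^2\to2$ is $k$-finally dense for each $k$. By Lemma \ref{space} each finite power of $X_c$ is hereditarily separable. None of these powers is Lindel\"of, since each maps continuously onto $X_c$.
\end{proof}

Following Definition 3.4 of \cite{CR}, call $\Phi:\omega_1\times\omega_1\to2$ an \emph{HFD$_w$ matrix} if for each uncountable $B\subseteq\omega_1$ there are a countably infinite $D\subseteq B$ and a $\delta<\omega_1$ such that each function from a finite subset of $\omega_1\setminus\delta$ to $2$ is a restriction of $\Phi(\alpha,\cdot)$ for some $\alpha\in D$. If $c:[\omega_1]^2\to 2$ is $1$-finally dense, then $\Phi(\alpha,\beta)=x_\alpha(\beta)$ is such a matrix, with $D=B\cap\delta$ for a large enough $\delta$. Conversely, the restriction of such a matrix to the pairs $\alpha<\beta$ is $1$-finally dense. Zenor \cite{Zenor} proved that there is a strong S-space if, and only if, there is a strong L-space. Thus:

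\begin{corollary}\label{matrix}
If $\p=\omega_1$, then there are an HFD$_w$ matrix and a strong L-space.
\end{corollary}

{\sf PID} is the statement that for each P-ideal $\mathcal{I}$ of countable subsets of a set $A$, containing the finite subsets of $A$, either some uncountable subset of $A$ has all its countable subsets in $\mathcal{I}$, or $A$ is a union of countably many sets having no infinite subset in $\mathcal{I}$.

\begin{theorem}[Todorcevic, \cite{T11}]\label{pid}
If {\sf PID} holds and $\p>\omega_1$, then there are no S-spaces.
\end{theorem}

\begin{theorem}[{\sf PID}]\label{equivalence}
The following are equivalent:
\begin{enumerate}
\item $\p>\omega_1$.
\item There are no S-spaces.
\item There are no strong S-spaces.
\item There are no strong L-spaces.
\item There is no HFD$_w$ matrix.
\end{enumerate}
\end{theorem}
\begin{proof}
$(1)\Rightarrow(2)$ is Theorem \ref{pid}, $(2)\Rightarrow(3)$ is trivial, and $(3)\Rightarrow(1)$ is Theorem \ref{main}. The equivalence of (3) and (4) is Zenor's theorem. $(2)\Rightarrow(5)$ follows from Lemma \ref{space} with $n=1$, and $(5)\Rightarrow(1)$ follows from Corollary \ref{matrix}.
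\end{proof}

Each hypothesis in the next corollary is known to imply $\p=\omega_1$; see \cite{Rothberger} and \cite{Farah}. We recall the short argument.

\begin{corollary}\label{souslin}
There are a strong S-space and a strong L-space
\begin{enumerate}
\item if $2^{\aleph_0}<2^{\aleph_1}$;
\item in each generic extension which has a new subset of $\omega_1$ but no new reals.
\end{enumerate}
In particular there are such spaces in each generic extension by a Souslin tree, and thus in each model of {\sf PFA}(S)[S].
\end{corollary}
\begin{proof}
Recursively choose infinite sets $A_s\subseteq\omega$, for $s\in{}^{<\omega_1}2$, so that $A_t\setminus A_s$ is finite when $s\subseteq t$, and $A_{s^\frown0}\cap A_{s^\frown1}=\emptyset$. If $f\in{}^{\omega_1}2$ and $P$ is an infinite pseudo-intersection of $\{A_{f\restriction\alpha}:\alpha<\omega_1\}$, then
\[
  f=\bigcup\{s:P\setminus A_s\mbox{ is finite}\}.
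\]
Thus $\p>\omega_1$ implies $2^{\aleph_1}\le2^{\aleph_0}$, and so $\p=\omega_1$ in case (1).

In case (2) choose the sets $A_s$ in the ground model. As there are no new reals, $\omega_1$ and ${}^{<\omega_1}2$ are the same in the extension. Let $f\in{}^{\omega_1}2$ be new. A pseudo-intersection $P$ as above would be in the ground model, and then so would $f$. Thus $\p=\omega_1$ in the extension. In both cases apply Theorem \ref{main} and Corollary \ref{matrix}. Finally, a Souslin tree has cardinality $\aleph_1$, adds no reals, and adds a new subset of itself.
\end{proof}

\section{Remarks}

\noindent{\bf A.} Theorem \ref{coloring} cannot be improved to give an HFD in ${}^{\omega_1}2$, for which every infinite subset must be dense in a tail of the product. In the Mathias model $\p=\omega_1$ and the splitting number is $\omega_2$ (see \cite{Blass}). There ${}^{\omega_1}2$ is sequentially compact, and a convergent sequence is not dense in any tail of the product.

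\smallskip
\noindent{\bf B.} The implication from the nonexistence of S-spaces to $\p>\omega_1$ is a theorem of {\sf ZFC}. For the converse, {\sf PID} cannot simply be omitted from Theorem \ref{equivalence}: Szentmikl\'ossy \cite{Sz} showed that S-spaces are consistent with ${\sf MA}+\neg{\sf CH}$.

\smallskip
\noindent{\bf C.} Eisworth, Nyikos and Shelah \cite{ENS} gave a model of $2^{\aleph_0}<2^{\aleph_1}$ with no locally compact first countable S-spaces. So the S-space in Theorem \ref{main} or Corollary \ref{souslin}(1) cannot be required to have both of these properties. We do not know whether $\p=\omega_1$ yields a first countable S-space. In particular, the question in \cite{Tall} whether {\sf PFA}(S)[S] excludes first countable S-spaces is not settled here.

\section{Examples}

\noindent{\bf Example 1:} If $\p=\omega_1$, there is a Dowker space of cardinality $\aleph_1$.

A Dowker space is a normal Hausdorff space which is not countably paracompact. Theorem A of the preprint \cite{CR} states that if there is an HFD$_w$ matrix, then there is a collectionwise ultranormal Dowker space of cardinality $\aleph_1$ whose square is not normal. In Theorem C of \cite{CR} the matrix is obtained from $\addm=\omega_1$. By Corollary \ref{matrix} the weaker hypothesis $\p=\omega_1$ suffices. Thus such a space also exists if $2^{\aleph_0}<2^{\aleph_1}$, and in each model of {\sf PFA}(S)[S].

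\smallskip
\noindent{\bf Example 2:} If $\p=\omega_1$, there is a function $c':[\omega_1]^2\to\omega_1$ such that for each $k$-family $\A$ and each $h:k\times k\to\omega_1$ there are $a<b$ in $\A$ with $c'(a(i),b(j))=h(i,j)$ for all $i,j<k$.

For $0<\beta<\omega_1$ fix a surjection $\pi_\beta:\omega\to\beta$, and put $c'(\alpha,\beta)=\pi_\beta(c(\alpha,\beta))$ with $c$ as in Theorem \ref{coloring}. Given $\A$ and $h$, take $\delta$ as in Definition \ref{fd}, and choose $b\in\A$ above $\delta$ and above all values of $h$. Choose $h':k\times b\to\omega$ with $\pi_{b(j)}(h'(i,b(j)))=h(i,j)$, and apply Definition \ref{fd} to $F=b$ and $h'$.

Taking $h$ constant, we see that $\p=\omega_1$ implies the coloring principle ${\rm Pr}_1(\omega_1,2,\omega)$. This principle was studied in Souslin extensions by Peng and Wu \cite{PW22}, and Peng \cite{Peng} derived it in certain Souslin extensions from a thin Kurepa family. By the proof of Corollary \ref{souslin} it holds in all Souslin extensions.

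\end{document}
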